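\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{parskip}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumb}{\sideset{}{^\flat}\sum}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Lc}{L\big(\tfrac12,\pi\otimes\chi\big)}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tRe}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{The first moment of twisted $\GL(4)$ $L$-functions at the central point with prescribed root number}
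\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost all moduli $q$ we prove an asymptotic formula for
$$
\sumb_{\chi\bmod q}F\big(\epsilon(\pi,\chi)\big)\Lc,
$$
where $\pi$ is a unitary cuspidal automorphic representation of $\GL_4(\mathbb{A}_{\mathbb{Q}})$, the character $\chi$ is even and primitive, $\epsilon(\pi,\chi)$ is the root number, and $F$ is any smooth function on the unit circle. It follows that there are non-vanishing twists with Gauss sum in any given arc, and that every sector of the complex plane contains arbitrarily large central values. The results are unconditional. They rest on an asymptotic large sieve for hyper-Kloosterman sums at the critical length.
\end{abstract}
\maketitle

\section{Introduction}
The non-vanishing of twisted $L$-functions at the central point is a classical problem with many arithmetic applications. Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n(\mathbb{A}_{\mathbb{Q}})$ of conductor $N$, and write
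\[
L(s,\pi)=\sum_{m\ge1}\frac{\lambda(m)}{m^s}.
\]
One expects that $\Lc\ne0$ for almost all primitive Dirichlet characters $\chi$. For $n=2$, infinitely many such characters were found by Shimura \cite{Sh} and Rohrlich \cite{Ro}. Luo \cite{Luo} settled the case $n=3$ by averaging over moduli with two prime factors of suitable sizes, and Blomer and Li \cite{BL} have since evaluated the first moment over all moduli $q\le Q$.

The case $n=4$ lies exactly on the boundary of Luo's method. It was resolved by Radziwi{\l\l} and Yang \cite{RY}, who evaluated
\begin{equation}\label{RYmoment}
\sum_{q\in\cQ}\ \sumstar_{\chi\bmod q}\chi(\pm1)\Lc
\end{equation}
for a thin set $\cQ$ of moduli $q\asymp Q$, where $\sum^*$ runs over primitive characters. They obtained $Q^2/(\log Q)^4$ non-vanishing twists. Li, Li and Lin \cite{LLL} treated the related product of a $\GL(3)$ and a $\GL(1)$ $L$-function.

Since the central values are complex numbers, one may also ask about their arguments. From now on let $n=4$. Let $\chi$ be an even primitive character modulo $q$ with $(q,N)=1$, and let $\epsilon_\chi=\tau(\chi)/\sqrt q$ be its normalized Gauss sum. The functional equation (see \cite{Luo} or \cite[Section 3]{RY}) gives
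\begin{equation}\label{FE}
\Lc=\epsilon(\pi,\chi)\,\overline{\Lc},\qquad \epsilon(\pi,\chi)=\eta_q\,\chi(N)\,\epsilon_\chi^4,
\end{equation}
where $|\eta_q|=1$ and $\eta_q$ does not depend on $\chi$. We have absorbed the ratio of the gamma factors at $\frac12$ into $\eta_q$, and we call $\epsilon(\pi,\chi)$ the root number. It determines the line through the origin on which the central value lies.

In low degree, non-vanishing with a restricted root number has been studied by several authors. Hough \cite{Hough} found large values of $L(\frac12,\chi)$ with prescribed angle. Blomer, Fouvry, Kowalski, Michel, Mili\'cevi\'c and Sawin \cite{BFKMMS} proved non-vanishing and large value theorems with angular constraints for twists of $\GL(2)$ forms. Recent results for Dirichlet $L$-functions, and for products of two of them, are due to Earnst \cite{Ea} and to Berta and zur Verth \cite{BzV}. It is natural to ask whether the theorem of Radziwi{\l\l} and Yang survives such a restriction. Their result leaves open, for example, the possibility that $\Lc$ vanishes whenever $\epsilon(\pi,\chi)$ is close to $-1$.

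The difficulty can be seen from the approximate functional equation
\[
\Lc\approx\sum_{m\le M_1}\frac{\lambda(m)\chi(m)}{\sqrt m}+\epsilon(\pi,\chi)\sum_{m\le M_2}\frac{\overline{\lambda(m)\chi(m)}}{\sqrt m},\qquad M_1M_2=Q^4 .
\]
Luo's method handles a sum weighted by Gauss sums only if its length is $o(Q^2)$. In \eqref{RYmoment} the first sum carries no Gauss sum, so averaging over $\chi$ produces the congruence $m\equiv\pm1\bmod q$. The proof in \cite{RY} uses a dispersion estimate for this congruence to take $M_1$ slightly above $Q^2$. Once a general power of the root number is inserted, both sums carry Gauss sums and there is no congruence. One of the two lengths is at least $Q^2$, so one needs cancellation in sums of hyper-Kloosterman sums at the critical length itself.

Our main new ingredient, Theorem \ref{ALS} below, supplies this cancellation. We say that a statement holds for \emph{almost all} $q$ in a given set if the exceptions have natural density zero.

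\begin{cor}\label{maincor}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_4(\mathbb{A}_{\mathbb{Q}})$ of conductor $N$. Let $I$ be a non-empty open arc of the unit circle, and let $B,\varepsilon>0$. For almost all $q$ with $(q,N)=1$ and $q\not\equiv2\bmod4$, each of the following conditions is satisfied by at least $q/(\log q)^{1+\varepsilon}$ even primitive characters $\chi\bmod q$:
\begin{enumerate}
\item[(i)] $\epsilon_\chi\in I$ and $\Lc\neq0$;
\item[(ii)] $\big|\Lc\big|>B$ and $\Lc/\big|\Lc\big|\in I$.
\end{enumerate}
\end{cor}

Odd characters can be handled in the same way, as only the gamma factors and $\eta_q$ change. We now state the main theorem. We write $\sum^\flat$ for a sum over even primitive characters and $\phi^\flat(q)$ for their number.

\begin{thm}\label{mainthm}
Let $\pi$ be as above. Let $F(z)=\sum_{k\in\mathbb{Z}}\widehat F(k)z^k$ be a smooth function on the unit circle, and let $a,b$ be coprime positive integers. For almost all $q$ with $(q,abN)=1$, we have
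\begin{align*}
\sumb_{\chi\bmod q}&F\big(\epsilon(\pi,\chi)\big)\chi(a)\overline{\chi}(b)\Lc\\
&=\phi^\flat(q)\left(\one_{a=1}\widehat F(0)\frac{\lambda(b)}{\sqrt b}+\one_{b=1}\widehat F(-1)\frac{\overline{\lambda(a)}}{\sqrt a}\right)+o(q).
\end{align*}
\end{thm}

The theorem and the corollary are deduced from Theorem \ref{twisted} in the appendix.

\begin{rem}
(a) For $a=b=1$, the theorem says that the mean of the central values with root number near $z$ is $1+z$.

(b) We do not assume the Ramanujan conjecture. Replacing $\pi$ by $\pi\otimes|\det|^{it}$ gives the same results at any fixed point of the critical line.

(c) We give no rate for the error term, and we do not obtain a positive proportion of non-vanishing.
\end{rem}

\subsection{Sketch of Proof}
For a non-zero rational number $\rho=u/v$ in lowest terms, $(q,\rho)=1$ means $(q,uv)=1$, and then $\chi(\rho)=\chi(u)\overline{\chi}(v)$. For integers $j$ and $m$ put
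\[
K_j(\rho m;q)=\sumstar_{\chi\bmod q}\epsilon_\chi^j\,\chi(\rho)\chi(m).
\]
If $j\ne0$, this is essentially $\sqrt q$ times a normalized hyper-Kloosterman sum of rank $|j|$. Roughly speaking, we must show that
\begin{equation}\label{sketch1}
\sum_{m\le Q^2}\frac{\lambda(m)}{\sqrt m}\,\cK(m)=o(Q^2),\qquad \cK(m)=\sum_{Q<q\le2Q}c_qK_j(m;q),
\end{equation}
for arbitrary $|c_q|\le1$. The large sieve bounds each dyadic block by $O(Q^2)$.

For $m\le Q^2/H$ with $H$ large, we use the device of Iwaniec \cite{Iw} and Luo \cite{Luo}. We write $q=rs$ with a small prime $r$ and keep $r$ outside the Cauchy--Schwarz inequality, which saves $r^{-1/4}$. Most moduli have suitable prime factors for all $H$ at once. Our estimates lose no logarithms, so only a bounded number of blocks $m\asymp Q^2$ remain.

In these blocks we use the multiplicativity of $\lambda$, in the manner of Daboussi \cite{Da} and K\'atai \cite{Ka}. This reduces \eqref{sketch1} to the orthogonality of $\cK(l_1m)$ and $\cK(l_2m)$ for fixed $l_1\ne l_2$. We obtain the following theorem, which is proved in Section \ref{sec:farey}. Here $\phi^*(q)$ is the number of primitive characters modulo $q$.

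\begin{thm}\label{ALS}
Fix an integer $j$ with $|j+1|\ge2$, non-zero rational numbers $\rho_1,\rho_2$, and $w\in C_c^\infty(0,\infty)$. For complex numbers $|c_q|\le1$ put
\[
\cK_i(m)=\sum_{\substack{Q<q\le2Q\\(q,\rho_i)=1}}c_qK_j(\rho_im;q).
\]
As $Q\to\infty$, we have, uniformly in $(c_q)$,
\[
\sum_m w\Big(\frac m{Q^2}\Big)\cK_1(m)\overline{\cK_2(m)}=\one_{\rho_1=\rho_2}\,Q^2\int_0^\infty w(y)\,dy\sum_{\substack{Q<q\le2Q\\(q,\rho_1)=1}}|c_q|^2\frac{\phi(q)\phi^*(q)}q+o(Q^4).
\]
\end{thm}

To prove it, we expand $\cK_i(m)$ in additive characters $e(-m\theta)$, where $\theta$ runs over Farey fractions. The coefficients $u_i(\theta)$ are hyper-Kloosterman sums of rank $|j+1|$. The off-diagonal terms are controlled by
\[
\sum_{0<\|\theta_1-\theta_2\|\ll Q^{-2}}|u_1(\theta_1)u_2(\theta_2)|,
\]
for which the Cauchy--Schwarz inequality gives $O(Q^2)$. We show that this sum of absolute values is $o(Q^2)$.

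A hyper-Kloosterman sum of rank at least $2$ to a prime modulus has mean square close to $1$, but its mean absolute value is bounded away from $1$. Hence the mass of $|u_i|^2$ is concentrated on a sparse set of fractions, defined by conditions at the small primes dividing the denominator. Savings of this kind go back to Hooley \cite{Hoo}; see also Fouvry and Michel \cite{FM}. Concentration alone does not improve on the Cauchy--Schwarz inequality. The new point is that the conditions attached to two neighbouring fractions are independent, so the mass of $u_1$ is rarely adjacent to the mass of $u_2$.

\section{A twisted moment}
Let $T\ge100$, and define $T_0=T$ and $\log T_{i+1}=(\log T_i)^2$. Let $\cQ=\cQ(Q,T)$ be the set of $q\in(Q,2Q]$ with the following property: for every $i\ge0$ with $T_{i+1}\le Q$, there is a prime $r\in(T_i,T_{i+1}]$ such that $r\,\|\,q$.

By the upper bound sieve, $O(Q/\log T_i)$ integers $q\le2Q$ have no prime factor in such an interval. Also, $O(Q/T)$ of them are divisible by the square of a prime exceeding $T$. Hence
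\begin{equation}\label{density}
\#\{Q<q\le2Q:\ q\notin\cQ\}\ll Q/\log T .
\end{equation}

Put $\lambda^\natural(x)=\lambda(x)/\sqrt x$ if $x$ is a positive integer, and $\lambda^\natural(x)=0$ otherwise. For $j\in\mathbb{Z}$, a positive rational number $\rho$, and $q$ coprime to $\rho$ and to $N$, define
\begin{align*}
M_j(\rho;q)&=\sumb_{\chi\bmod q}\epsilon_\chi^j\,\chi(\rho)\Lc,\\
E_j(\rho;q)&=M_j(\rho;q)-\phi^\flat(q)\Big(\one_{j=0}\,\lambda^\natural(1/\rho)+\one_{j=-4}\,\eta_q\overline{\lambda^\natural(N\rho)}\Big).
\end{align*}
For the other $q$ we set $E_j(\rho;q)=0$.

\begin{thm}\label{twisted}
Let $j\notin\{-1,-2,-3\}$. Then
\begin{equation}\label{twisted1}
\limsup_{Q\to\infty}\frac1{Q^2}\sum_{q\in\cQ}|E_j(\rho;q)|\ll(1+|j|)\,T^{-1/5}.
\end{equation}
If moreover $j\ne0,-4$, then for every $Q\ge1$,
\begin{equation}\label{twisted2}
\sum_{q\in\cQ}|E_j(\rho;q)|\ll|j|(\log T)^2Q^2 .
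\end{equation}
The implied constants depend only on $\pi$.
\end{thm}

\section*{Notation and assumptions}
The representation $\pi$ is fixed, and all implied constants may depend on it. We write $e(x)=e^{2\pi ix}$ and $\widehat w(x)=\int w(y)e(-xy)\,dy$. The distance from $x$ to the nearest integer is $\|x\|$, and $d(n)$ is the number of divisors of $n$. A bar over a residue class denotes its inverse, and a starred sum over residue classes runs over reduced classes. In a sum involving $\chi(\rho)$ or $K_j(\rho m;q)$, the modulus $q$ is always coprime to $\rho$.

We fix a Schwartz function $w_0\ge0$ such that $w_0\ge1$ on $[0,1]$ and $\widehat w_0$ is supported in $[-1,1]$.

\section{Preliminary setup}
\subsection{Some lemmas}
We begin with the facts that we need about $\pi$.

\begin{lem}\label{lem:RS}
\begin{enumerate}
\item[(a)] There is $\delta>0$ such that $\lambda(m)\ll m^{1/2-\delta}$.
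\item[(b)] We have $\sum_{m\le x}|\lambda(m)|^2\ll x$.
\item[(c)] As $y\to\infty$,
\[
\Delta(y):=\limsup_{x\to\infty}\frac1x\sum_{\substack{n\le x\\p\mid n\Rightarrow p>y}}|\lambda(n)|^2\longrightarrow0 .
\]
\item[(d)] We have $\sum_p|\lambda(p)|^2/p=\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from the bounds towards the Ramanujan conjecture in \cite{LRS,MS}.

For $p\nmid N$, Cauchy's identity for Schur polynomials shows that the coefficient of $p^{-ks}$ in $L_p(s,\pi\times\widetilde\pi)$ is at least $|\lambda(p^k)|^2$. Let $y\ge N$. By Rankin--Selberg theory (see \cite[Section 2]{RS}), the product $\prod_{p>y}L_p(s,\pi\times\widetilde\pi)$ converges for $\tRe s>1$ and is holomorphic on $\tRe s\ge1$, apart from a simple pole at $s=1$. The residue is a constant multiple of $\prod_{p\le y}L_p(1,\pi\times\widetilde\pi)^{-1}$, and this tends to $0$ because of the pole. The Wiener--Ikehara theorem now gives (c). It also gives (b), since by (a) the series $\sum|\lambda(l)|^2/l$ over $y$-smooth $l$ converges.

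Finally, Hypothesis H of \cite{RS} holds for $\GL(4)$ by Kim \cite{Kim}. It implies that the higher prime powers contribute $O(1)$ to $\log L(s,\pi\times\widetilde\pi)$ as $s\to1^+$, which gives (d).
\end{proof}

\begin{lem}\label{lem:AFE}
There is a smooth function $V$ on $(0,\infty)$, depending only on $\pi$, with $V(y)\to1$ as $y\to0$ and $|V(y)|+y|V'(y)|\ll(1+y)^{-2}$, such that the following holds. If $\chi\bmod q$ is even and primitive, $(q,N)=1$ and $X>0$, then
\[
\Lc=A(\chi;X^{-1})+\epsilon(\pi,\chi)\overline{A(\chi;X)},\qquad A(\chi;X)=\sum_{m\ge1}\frac{\lambda(m)\chi(m)}{\sqrt m}V\Big(\frac m{Xq^2}\Big).
\]
\end{lem}
\begin{proof}
This is the usual approximate functional equation \cite[Theorem 5.3]{IK}, with
\[
V(y)=\frac1{2\pi i}\int_{(2)}\Big(\frac y{\sqrt N}\Big)^{-s}\frac{L(\frac12+s,\pi_\infty)}{L(\frac12,\pi_\infty)}e^{s^2}\frac{ds}s .
\]
The properties of $V$ follow by shifting the contour, since $L(s,\pi_\infty)$ is holomorphic for $\tRe s>\frac12-\delta$ by \cite{LRS,MS}.
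\end{proof}

Next we turn to the character sums. Throughout the paper we put
\[
\kappa=j+1,\qquad U(x;q)=q^{-1/2}K_\kappa(x;q).
\]

\begin{lem}\label{lem:U}
For every $j\in\mathbb{Z}$ we have
\begin{gather}
K_j(\rho m;q)=\sumstar_{a\bmod q}U(\rho\bar a;q)\,e\Big(-\frac{am}q\Big),\label{expand}\\
\sum_{x\bmod q}|U(x;q)|^2=\frac{\phi(q)\phi^*(q)}q\le q,\label{parseval}\\
U(x;rs)=U(xs^\kappa;r)\,U(xr^\kappa;s)\qquad\text{for }(r,s)=1.\label{mult}
\end{gather}
Moreover, for $|c_q|\le1$, with an absolute implied constant,
\begin{equation}\label{LS}
\sum_{m\le M}\Big|\sum_{q\le2Q}c_qK_j(\rho m;q)\Big|^2\ll(M+Q^2)Q^2 .
\end{equation}
\end{lem}
\begin{proof}
A primitive character satisfies $\chi(m)=q^{-1/2}\epsilon_\chi\sum_a\overline{\chi}(a)e(-am/q)$ for all $m$, and this gives \eqref{expand}. Orthogonality gives \eqref{parseval}. The identity $\epsilon_{\chi_1\chi_2}=\chi_1(s)\chi_2(r)\epsilon_{\chi_1}\epsilon_{\chi_2}$, for $\chi_1\bmod r$ and $\chi_2\bmod s$, gives \eqref{mult}. The bound \eqref{LS} is the dual form of the multiplicative large sieve \cite[Theorem 7.13]{IK}.
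\end{proof}

\begin{lem}\label{lem:local}
Let $|\kappa|\ge2$, let $p$ be a prime, and let $t,t',\nu\in\mathbb{F}_p^\times$. With absolute implied constants,
\begin{gather}
\sum_{\substack{c\bmod p\\c\ne0,\nu}}U(t\bar c;p)\,\overline{U\big(t'\,\overline{c-\nu};p\big)}\ll\kappa^2\sqrt p,\label{local1}\\
\sum_{x\bmod p}|U(tx;p)|^2e\Big(\frac{\nu x}p\Big)\ll\kappa^2\sqrt p.\label{local2}
\end{gather}
There is also $\gamma=\gamma(\kappa)>0$ such that, for all $p$ sufficiently large in terms of $\kappa$,
\begin{equation}\label{local3}
\frac1{p-1}\sumstar_{x\bmod p}|U(x;p)|\le1-\gamma .
\end{equation}
\end{lem}
\begin{proof}
Put $n=|\kappa|$ and
\[
\Kl_n(x;p)=p^{-(n-1)/2}\sum_{x_1\cdots x_n\equiv x\bmod p}e\Big(\frac{x_1+\dots+x_n}p\Big).
\]
Open the Gauss sums and add the principal character. For $p\nmid x$ we find that $U(x;p)$ equals $(1-p^{-1})\Kl_n(\bar x;p)+O(p^{-1})$ if $\kappa>0$, and $(1-p^{-1})\overline{\Kl_n(x;p)}+O(p^{-1})$ if $\kappa<0$. Since $|\Kl_n|\le n$, the error terms are harmless.

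We use the following results of Deligne and Katz \cite[Theorem 4.1.1 and Chapter 7]{Katz}. Up to sign, $\Kl_n$ is the trace function of a geometrically irreducible lisse sheaf of rank $n$ and weight $0$ on $\mathbb{G}_m$. Its monodromy at $0$ is a single unipotent Jordan block, and all its breaks at $\infty$ equal $1/n$. Let $\cF$ and $\cF'$ be pullbacks of this sheaf, or of its dual, under maps $x\mapsto\alpha x^{\pm1}$. They are ramified at both $0$ and $\infty$, with all breaks at most $1/n<1$.

For \eqref{local1}, let $\cF'_\nu$ be the translate of $\cF'$ by $\nu$, and consider $\cF\otimes(\cF'_\nu)^\vee$ on $\mathbb{P}^1\setminus\{0,\nu,\infty\}$. The sheaf $\cF'_\nu$ is ramified at $\nu$ and $\cF$ is not. They are therefore not geometrically isomorphic, and $H^2_c=0$. Each of the three Swan conductors is at most $n$, so the Euler--Poincar\'e formula gives $\dim H^1_c\le n^2+3n$.

For \eqref{local2}, consider on $\mathbb{G}_m$ the product of $\cF\otimes\cF^\vee$ with a non-trivial Artin--Schreier sheaf. All its breaks at $\infty$ equal $1$, so $H^2_c=0$ and $\dim H^1_c\le n^2+n$. In both cases the bound follows from Deligne's theorem \cite{De}.

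Finally, by Katz's equidistribution theorem \cite[Theorem 11.1 and Chapter 13]{Katz}, the left side of \eqref{local3} tends to $\int_G|\operatorname{tr}g|\,dg$ as $p\to\infty$. Here $G=\mathrm{SU}(n)$ for odd $n$ and $G=\mathrm{USp}(n)$ for even $n$. This integral is less than $1$, because $\int_G|\operatorname{tr}g|^2\,dg=1$ and $|\operatorname{tr}g|$ is not constant.
\end{proof}

\subsection{Dissection}
For $j\in\mathbb{Z}$, a non-zero rational number $\rho$ of either sign, and a function $g$ on $(0,\infty)$, put
\[
S_j(\rho;g)=\sum_{q\in\cQ}\Big|\sum_{m\ge1}\frac{\lambda(m)}{\sqrt m}\,g\Big(\frac m{Q^2}\Big)K_j(\rho m;q)\Big|.
\]
When $j=0$, the term with $\rho m=1$ is omitted. If $|g|\le1$ and $g$ is supported in $[Y,2Y]$, then the Cauchy--Schwarz inequality, Lemma \ref{lem:RS}(b) and \eqref{LS} give
\begin{equation}\label{trivial}
S_j(\rho;g)\ll(1+Y)^{1/2}Q^2,
\end{equation}
uniformly in $j$ and $\rho$. We improve on this in three cases.

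\subsubsection{Sums without Gauss sums}
For $j=0$ we need only lengths below $Q^2$.

\begin{prop}\label{prop:zero}
If $X\ge1$ and $|g(y)|\le(1+Xy)^{-2}$, then $S_0(\rho;g)\ll_\rho X^{-1/4}Q^2$.
\end{prop}

\subsubsection{Short sums}
This is where the definition of $\cQ$ is used.

\begin{prop}\label{prop:short}
Let $|j+1|\ge2$. If $|g|\le1$ and $g$ is supported in $(0,T_1^{-2}]$, then
\[
S_j(\rho;g)\ll|j|\,T^{-1/5}Q^2,
\]
with an implied constant depending only on $\pi$.
\end{prop}

\subsubsection{Sums of critical length}
The remaining range is covered by the following result.

\begin{prop}\label{prop:critical}
Fix $j$ with $|j+1|\ge2$, and fix $\rho$ and $g\in C_c^\infty(0,\infty)$. Then $S_j(\rho;g)=o(Q^2)$ as $Q\to\infty$.
\end{prop}

The three propositions are proved in Sections \ref{sec:zero}, \ref{sec:short} and \ref{sec:critical}.

\section{Proof of Theorem \ref{twisted}}
Let $|j+1|\ge2$ and $X\ge1$, and let $g$ be smooth with $g(y)\ll(1+y/X)^{-2}$. We use Proposition \ref{prop:short} for $y\le T_1^{-2}$ and \eqref{trivial} on the remaining dyadic intervals. This gives
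\begin{equation}\label{unif}
S_j(\rho;g)\ll\big(|j|+(\log T)^2+X^{1/2}\big)Q^2 .
\end{equation}
Next let $Y$ be large, and split $g$ smoothly into three pieces supported in $(0,T_1^{-2}]$, $[T_1^{-2}/2,2Y]$ and $[Y,\infty)$. We bound their contributions by Proposition \ref{prop:short}, Proposition \ref{prop:critical} and \eqref{trivial} respectively. The third is $O(X^2Y^{-3/2}Q^2)$. Letting $Q\to\infty$ and then $Y\to\infty$, we get
\begin{equation}\label{limit}
\limsup_{Q\to\infty}Q^{-2}S_j(\rho;g)\ll|j|\,T^{-1/5},
\end{equation}
where the implied constant does not depend on $X$.

The weight in Lemma \ref{lem:AFE} depends on $q$. For $Z>0$ and $Q<q\le2Q$, write
\[
V\Big(\frac m{Zq^2}\Big)=g_0\Big(\frac m{Q^2}\Big)+\int_1^{q/Q}g_\xi\Big(\frac m{Q^2}\Big)d\xi,\qquad g_0(y)=V\Big(\frac yZ\Big),\quad g_\xi(y)=\frac{\partial}{\partial\xi}V\Big(\frac y{Z\xi^2}\Big).
\]
All these functions are $O((1+y/Z)^{-2})$. Detecting even characters by $\frac12(1+\chi(-1))$, we obtain for $j\ne0$
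\begin{equation}\label{separate}
\sum_{q\in\cQ}\Big|\sumb_{\chi\bmod q}\epsilon_\chi^j\chi(\rho)A(\chi;Z)\Big|\le\sum_\pm\Big(S_j(\pm\rho;g_0)+\int_1^2S_j(\pm\rho;g_\xi)\,d\xi\Big).
\end{equation}
If $|j+1|\ge2$ and $Z=X\ge1$, the left side therefore satisfies the bound \eqref{unif}. By Fatou's lemma it also satisfies \eqref{limit}.

We now prove the theorem. By \eqref{FE},
\[
M_j(\rho;q)=\eta_q\,\overline{M_{-4-j}\big(1/(N\rho);q\big)},
\]
and the main terms obey the same relation. We may thus assume that $j\ge0$. Lemma \ref{lem:AFE} gives
\begin{equation}\label{twosums}
M_j(\rho;q)=\sumb_{\chi\bmod q}\epsilon_\chi^j\chi(\rho)A(\chi;X^{-1})+\eta_q\,\overline{\sumb_{\chi\bmod q}\epsilon_\chi^{-4-j}\chi\big(1/(N\rho)\big)A(\chi;X)} .
\end{equation}
If $j\ge1$, we take $X=1$. The preceding bounds apply to both exponents $j$ and $-4-j$, and they yield \eqref{twisted1} and \eqref{twisted2}.

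If $j=0$, we take $X$ large and fixed. The second sum in \eqref{twosums} contributes $O(T^{-1/5})$ to \eqref{twisted1}. In the first sum, the term omitted from $S_0$ equals
\[
\tfrac12\phi^*(q)\lambda^\natural(1/\rho)V\Big(\frac X{\rho q^2}\Big)=\phi^\flat(q)\lambda^\natural(1/\rho)+o(q),
\]
because $\phi^\flat(q)=\frac12\phi^*(q)+O(1)$. The other terms are bounded by the right side of \eqref{separate} with $Z=X^{-1}$. By Proposition \ref{prop:zero} this is $O_\rho(X^{-1/4}Q^2)$. Letting $X\to\infty$ completes the proof. \qed

\section{Sums without Gauss sums}\label{sec:zero}
\begin{lem}\label{lem:zero}
For $M\ge1$ and $|c_q|\le1$, we have
\[
\sum_{\substack{m\le M\\\rho m\ne1}}\Big|\sum_{q\le2Q}c_qK_0(\rho m;q)\Big|^2\ll_\rho MQ^2+M^{1/2}Q^3 .
\]
\end{lem}
\begin{proof}
Write $\rho=u/v$ in lowest terms. For $k\mid q$, the condition $k\mid um-v$ forces $(m,k)=1$. The orthogonality relation for primitive characters therefore gives
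\[
K_0(\rho m;q)=\sum_{kl=q}\mu(l)\phi(k)\,\one_{k\mid um-v}\sum_{f\mid(l,m)}\mu(f).
\]
After expanding the square, we have to count
\[
\mathcal{N}=\#\big\{m\le M:\ um\ne v,\ [k,k']\mid um-v,\ [f,f']\mid m\big\}.
\]
The two divisibility conditions define either the empty set or a single residue class, of density $\sigma\le1/[k,k']$. Thus $\mathcal{N}=\sigma M+O(1)$. We also have $\mathcal{N}\ll_\rho M/[k,k']$, since $0<|um-v|\ll_\rho M$. It follows that
\[
\mathcal{N}=\sigma M+O_\rho\Big(\big(M/[k,k']\big)^{1/2}\Big).
\]
For given $q$ and $q'$, the terms $\sigma M$ add up to $M$ times the mean value of $K_0(\rho m;q)\overline{K_0(\rho m;q')}$ over a full period. Distinct primitive characters are orthogonal, so this mean vanishes for $q\ne q'$ and is at most $q$ for $q=q'$. These terms contribute $O(MQ^2)$.

Writing $t=(k,k')$, we see that the error terms contribute
\[
\ll_\rho M^{1/2}\sum_{l,l'}d(l)d(l')\sum_{\substack{k\le2Q/l\\k'\le2Q/l'}}(kk't)^{1/2}\ll M^{1/2}Q^3\sum_{l,l',t}\frac{d(l)d(l')}{(ll't)^{3/2}}\ll M^{1/2}Q^3 .\qedhere
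\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:zero}}
We split the sum over $m$ into dyadic blocks $m\asymp YQ^2$. By the Cauchy--Schwarz inequality, Lemma \ref{lem:RS}(b) and Lemma \ref{lem:zero}, such a block contributes
\[
\ll_\rho Q^2\big(Y^{1/2}+Y^{1/4}\big)(1+XY)^{-2}.
\]
The sum over dyadic $Y$ is $O_\rho(X^{-1/4}Q^2)$. \qed

\section{Short sums}\label{sec:short}
The next lemma is a form of Luo's estimate \cite{Luo}; compare \cite[Proposition 1]{RY}. We use Deligne's bound only at the prime $r$, and \eqref{parseval} for the cofactor. As a result no divisor function appears, and $q$ need not be squarefree.

\begin{lem}\label{lem:Luo}
Let $|j+1|\ge2$ and $M\ge1$, and let $r$ be a prime. For $|c_q|\le1$ we have
\[
\sum_{m\le M}\Big|\sum_{\substack{q\le2Q\\r\|q}}c_qK_j(\rho m;q)\Big|^2\ll j^2\,\frac{Q^2}r\Big(M+\frac{Q^2}{r^{3/2}}\Big),
\]
with an absolute implied constant.
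\end{lem}
\begin{proof}
Write $q=rs$ with $r\nmid s$ and $s\le S:=2Q/r$. In \eqref{expand} put $a=br+cs$. By \eqref{mult}, the sum over $q$ equals
\[
\sum_{\beta=b/s}v(\beta)\sumstar_{c\bmod r}U(t_s\bar c;r)\,e\Big(-m\Big(\beta+\frac cr\Big)\Big).
\]
Here $\beta$ runs over reduced fractions modulo $1$ with $s\le S$ and $r\nmid s$, and
\[
t_s=\rho s^{\kappa-1},\qquad v(b/s)=c_{rs}U(\rho r^{\kappa-1}\bar b;s).
\]
By \eqref{parseval}, $\sum_\beta|v(\beta)|^2\le S^2$.

We insert the majorant $w_0(m/M)$, expand the square and apply Poisson summation in $m$. With $\nu=c-c'$, the sum in the lemma is
\[
\ll M\sum_{\beta,\beta'}|v(\beta)v(\beta')|\sum_{\substack{\nu\bmod r\\\|\beta-\beta'+\nu/r\|\le1/M}}\Big|\sum_{\substack{c\bmod r\\c\ne0,\nu}}U(t_s\bar c;r)\overline{U\big(t_{s'}\overline{c-\nu};r\big)}\Big|.
\]
The innermost sum is at most $r$ for $\nu=0$ by \eqref{parseval}, and it is $O(j^2\sqrt r)$ for $\nu\ne0$ by \eqref{local1}.

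The fractions $\beta'$ are $S^{-2}$-spaced. The fractions $\beta'-\nu/r$ are distinct modulo $1$ and $(rS^2)^{-1}$-spaced. Using $2|v(\beta)v(\beta')|\le|v(\beta)|^2+|v(\beta')|^2$, we arrive at the bound
\[
\ll MS^2\Big(r\Big(1+\frac{S^2}M\Big)+j^2\sqrt r\Big(1+\frac{rS^2}M\Big)\Big)\ll j^2S^2\big(Mr+r^{3/2}S^2\big).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:short}}
We split the range $m\le Q^2T_1^{-2}$ into the blocks
\[
Q^2T_{i+2}^{-2}<m\le Q^2T_{i+1}^{-2}\qquad(i\ge0).
\]
By Lemma \ref{lem:RS}(b), the sum of $|\lambda(m)|^2/m$ over the $i$-th block is $\ll\log T_{i+2}=(\log T_i)^4$. If this block is non-empty, then $T_{i+1}\le Q$, so every $q\in\cQ$ is exactly divisible by some prime $r\in(T_i,T_{i+1}]$.

For each such $r$ we apply the Cauchy--Schwarz inequality and Lemma \ref{lem:Luo}. The block contributes
\[
\ll|j|(\log T_i)^2\sum_{T_i<r\le T_{i+1}}\Big(\frac{Q^2}{T_{i+1}r^{1/2}}+\frac{Q^2}{r^{5/4}}\Big)\ll|j|\,Q^2(\log T_i)^2\,T_i^{-1/4}.
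\]
Summing over $i$ proves the proposition. \qed

\section{Neighbouring Farey fractions}\label{sec:farey}
In this section $j,\rho_1,\rho_2$ are fixed as in Theorem \ref{ALS}, and implied constants may depend on them. We let $\theta_1,\theta_2$ run over reduced fractions modulo $1$ with denominator in $(Q,2Q]$. Put
\[
u_i(a/q)=U(\rho_i\bar a;q)\quad\text{if }(q,\rho_i)=1,
\]
and $u_i(a/q)=0$ otherwise. The fractions are $(2Q)^{-2}$-spaced, and $\sum_\theta|u_i(\theta)|^2\ll Q^2$ by \eqref{parseval}.

\begin{prop}\label{prop:disjoint}
For every fixed $H\ge1$, as $Q\to\infty$,
\[
\mathcal{D}:=\sum_{0<\|\theta_1-\theta_2\|\le H/Q^2}|u_1(\theta_1)u_2(\theta_2)|=o(Q^2).
\]
\end{prop}

\subsection{Set up}
Let $\cP$ be a finite set of primes $p>4H$ which are coprime to $\rho_1$ and $\rho_2$ and satisfy \eqref{local3}. Put $W=\prod_{p\in\cP}p^2$, and let $P>4HW$. Both $\cP$ and $P$ are fixed as $Q\to\infty$.

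We call $q$ \emph{good} if $\ell\,\|\,q$ for some prime $\ell>P$. Any other $q$ is a squarefree $P$-smooth number times a squarefull number, so there are $O_P(Q^{1/2})$ of them up to $2Q$. Each fraction has $O(H)$ neighbours in $\mathcal{D}$. By the Cauchy--Schwarz inequality and \eqref{parseval}, the pairs in which some denominator is not good contribute $O_P(HQ^{7/4})$. We discard these pairs, as well as those in which the denominator of $\theta_i$ is not coprime to $\rho_i$.

Let $q_0$ be the product of the primes $p\in\cP$ with $p\,\|\,q$. By \eqref{mult}, we have $|u_i|=R_iv_i$, where
\[
R_i(a/q)=\prod_{p\mid q_0}\big|U\big(\rho_i\bar a(q/p)^\kappa;p\big)\big|,\qquad v_i(a/q)=\big|U\big(\rho_i\bar aq_0^\kappa;q/q_0\big)\big|.
\]
We apply the inequality of arithmetic and geometric means to the factors $v_i$ only:
\[
2|u_1(\theta_1)u_2(\theta_2)|\le R_1(\theta_1)R_2(\theta_2)\big(v_1(\theta_1)^2+v_2(\theta_2)^2\big).
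\]
By symmetry, it suffices to bound the sum $\mathcal{D}_1$ of $R_1(\theta_1)v_1(\theta_1)^2R_2(\theta_2)$ over the remaining pairs.

Write $\theta_1=a/q$ and $\theta_2=a'/q'$, choosing $a'$ so that $|a/q-a'/q'|\le H/Q^2$. Then $h=aq'-a'q$ satisfies $0<|h|\le4H$. With $x=\bar a\bmod q$, we have
\[
q'\equiv hx\bmod q,
\]
and the pair is determined by $(q,x,h,q')$.

Suppose that $p\in\cP$ divides $q'$. Then $p\nmid q$, because $(q,q')\mid h$ and $p>4H$. Moreover $\overline{a'}\equiv-q\bar h\bmod p$. Therefore
\[
R_2(\theta_2)=G_h(q,q'):=\prod_{p\in\cP}G_{h,p}(q,q'),
\]
where, for all integers $q$ and $q'$, we define
\[
G_{h,p}(q,q')=\begin{cases}\big|U\big(-\rho_2\,q\bar h\,(q'/p)^\kappa;p\big)\big|&\text{if }p\nmid q\text{ and }p\,\|\,q',\\1&\text{otherwise.}\end{cases}
\]
Thus $R_2(\theta_2)$ depends only on $h$ and on the two denominators modulo $W$.

Put $f_q(x)=R_1(\bar x/q)v_1(\bar x/q)^2$ if $(x,q)=1$, and $f_q(x)=0$ otherwise. By positivity,
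\begin{equation}\label{D1}
\mathcal{D}_1\le\sum_{0<|h|\le4H}\ \sum_{\substack{Q<q\le2Q\\q\text{ good},\ (q,\rho_1)=1}}\mathcal{T}_h(q),\qquad\mathcal{T}_h(q)=\sum_{x\bmod q}f_q(x)\sum_{q'\equiv hx\bmod q}w_0\Big(\frac{q'}{2Q}\Big)G_h(q,q').
\end{equation}

\subsection{Proof of Proposition \ref{prop:disjoint}}
Fix $h$ and $q$ in \eqref{D1}, and choose a prime $\ell>P$ with $\ell\,\|\,q$. By \eqref{mult}, $f_q$ is a product of non-negative functions to pairwise coprime moduli, namely the primes $p\mid q_0$, the prime $\ell$, and $q/(q_0\ell)$. Each of these functions has mean at most $1$, by \eqref{parseval} and the Cauchy--Schwarz inequality. The function modulo $\ell$ has the form $|U(tx;\ell)|^2$ with $\ell\nmid t$. The Chinese remainder theorem and \eqref{local2} now give
\begin{equation}\label{fhat}
\sum_{x\bmod q}f_q(x)\le q,\qquad\sum_{x\bmod q}f_q(x)e\Big(\frac{nx}q\Big)\ll\frac q{\sqrt P}\quad\text{if }\ell\nmid n .
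\end{equation}

The function $q'\mapsto G_h(q,q')$ has period $W_q=\prod_{p\in\cP,\,p\nmid q}p^2$, which is coprime to $q$. Poisson summation modulo $qW_q$ yields
\[
\mathcal{T}_h(q)=\frac{2Q}{qW_q}\sum_{\nu\in\mathbb{Z}}\widehat w_0\Big(\frac{2Q\nu}{qW_q}\Big)\sum_{x\bmod q}f_q(x)e\Big(\frac{\nu h\overline{W_q}x}q\Big)\sum_{y\bmod W_q}G_h(q,y)e\Big(\frac{\nu\bar qy}{W_q}\Big).
\]
Only $|\nu|\le W$ occur. If $\nu\ne0$, then $0<|\nu h|<\ell$, so the second bound in \eqref{fhat} applies. Hence
\[
\mathcal{T}_h(q)\ll\frac QW\sum_{y\bmod W}G_h(q,y)+O_{\cP}\Big(\frac Q{\sqrt P}\Big),
\]
where the constant in the first term does not depend on $\cP$.

We sum the right side over all $q\in(Q,2Q]$, assuming $Q\ge W$. This leads to the mean of $G_h$ over $(\mathbb{Z}/W\mathbb{Z})^2$, which is the product of the means of the $G_{h,p}$. The conditions $p\nmid q$ and $p\,\|\,y$ hold for a proportion $p^{-1}(1-p^{-1})^2\ge1/(4p)$ of the pairs $(q,y)$. For fixed such $y$, the argument of $U$ runs uniformly over $\mathbb{F}_p^\times$ as $q$ varies. By \eqref{local3}, the mean of $G_{h,p}$ is therefore at most $1-\gamma/(4p)$. We conclude that
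\[
\limsup_{Q\to\infty}\frac{\mathcal{D}}{Q^2}\ll H\prod_{p\in\cP}\Big(1-\frac\gamma{4p}\Big)+O_{\cP}\Big(\frac H{\sqrt P}\Big).
\]
Let $P\to\infty$, and then enlarge $\cP$ so that $\sum_{p\in\cP}1/p\to\infty$. This proves the proposition. \qed

\subsection{Proof of Theorem \ref{ALS}}
By \eqref{expand} and Poisson summation, the sum in the theorem equals
\[
Q^2\sum_{\theta_1,\theta_2}c_{q_1}\overline{c_{q_2}}\,u_1(\theta_1)\overline{u_2(\theta_2)}\sum_{n\in\mathbb{Z}}\widehat w\big(Q^2(\theta_1-\theta_2+n)\big),
\]
where $q_i$ is the denominator of $\theta_i$. The sum over $n$ is $\ll_w(1+Q^2\|\theta_1-\theta_2\|)^{-2}$. By the spacing of the fractions, the pairs with $\|\theta_1-\theta_2\|>H/Q^2$ contribute $O_w(Q^4/H)$. By Proposition \ref{prop:disjoint}, the other pairs with $\theta_1\ne\theta_2$ contribute $o(Q^4)$. Since $H$ is arbitrary, the off-diagonal terms are $o(Q^4)$, uniformly in $(c_q)$.

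On the diagonal, the sum over $n$ is $\widehat w(0)+O_w(Q^{-4})$. For $q$ coprime to $\rho_1$ and $\rho_2$ we have
\[
\sumstar_{a\bmod q}u_1(a/q)\overline{u_2(a/q)}=\frac{\phi(q)}q\sumstar_{\chi\bmod q}\chi(\rho_1/\rho_2).
\]
This gives the main term if $\rho_1=\rho_2$. If $\rho_1/\rho_2=u/v\ne1$ in lowest terms, the character sum is at most $\sum_{k\mid u-v}\phi(k)=|u-v|$ in absolute value, and the diagonal contributes $O_w(Q^3)$. \qed

\section{Sums of critical length}\label{sec:critical}
We now prove Proposition \ref{prop:critical}. Put $w(t)=t^{-1/2}g(t)$, and suppose that $w$ is supported in $(0,C]$. We must show that
\begin{equation}\label{goal}
\sum_m\lambda(m)w\Big(\frac m{Q^2}\Big)\cK(m)=o(Q^3),\qquad\cK(m)=\sum_{Q<q\le2Q}c_qK_j(\rho m;q),
\end{equation}
uniformly for $|c_q|\le1$ supported on $(q,\rho)=1$.

Fix $y\ge2$ and $J\ge1$. In this section the implied constants may depend on $w$, but not on $y$ or $J$. Write $m=ln$, where all prime factors of $l$ are at most $y$ and all prime factors of $n$ exceed $y$. Then $\lambda(m)=\lambda(l)\lambda(n)$.

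By the Cauchy--Schwarz inequality, Lemma \ref{lem:RS}(b) and \eqref{LS}, the terms with $l\ge2^J$ contribute
\begin{equation}\label{tail}
\ll Q^3\Bigg(\sum_{\substack{l\ge2^J\\l\ y\text{-smooth}}}\frac{|\lambda(l)|^2}l\Bigg)^{1/2}.
\end{equation}
By Lemma \ref{lem:RS}(a), this is the tail of a convergent series.

Now let $0\le i<J$, and let $\mathcal{L}_i$ be the set of $y$-smooth integers in $[2^i,2^{i+1})$. The terms with $l\in\mathcal{L}_i$ contribute at most $(\mathcal{A}_i\mathcal{B}_i)^{1/2}$, where
\[
\mathcal{A}_i=\sum_{\substack{n\le CQ^2/2^i\\p\mid n\Rightarrow p>y}}|\lambda(n)|^2,\qquad\mathcal{B}_i=\sum_{n\ge1}\Big|\sum_{l\in\mathcal{L}_i}\lambda(l)w\Big(\frac{ln}{Q^2}\Big)\cK(ln)\Big|^2 .
\]
By definition, $\mathcal{A}_i\le(\Delta(y)+o(1))CQ^2/2^i$.

We expand the square in $\mathcal{B}_i$. To each of the finitely many pairs $(l_1,l_2)$ we apply Theorem \ref{ALS}, with $\rho_1=\rho l_1$, $\rho_2=\rho l_2$ and the test function $t\mapsto w(l_1t)\overline{w(l_2t)}$. Only the pairs with $l_1=l_2$ give a main term, so
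\[
\mathcal{B}_i\ll Q^4\sum_{l\in\mathcal{L}_i}\frac{|\lambda(l)|^2}l+o(Q^4)\ll Q^4
\]
for large $Q$. Summing over $i$, we see that the terms with $l<2^J$ contribute
\[
\ll\big(\Delta(y)^{1/2}+o(1)\big)Q^3 .
\]
We let $Q\to\infty$, then $J\to\infty$ in \eqref{tail}, and finally $y\to\infty$. By Lemma \ref{lem:RS}(c), this proves \eqref{goal}. \qed

\appendix
\section{Proof of Theorem \ref{mainthm} and Corollary \ref{maincor}}
\subsection{Proof of Theorem \ref{mainthm}}
By \eqref{FE}, the left side of the formula equals
\[
\sum_{k\in\mathbb{Z}}\widehat F(k)\,\eta_q^k\,M_{4k}\big(N^ka/b;q\big).
\]
The main terms for $k=0$ and $k=-1$ are those in the statement. The remainder $E(q)$ satisfies
\[
|E(q)|\le\sum_k|\widehat F(k)|\,\big|E_{4k}(N^ka/b;q)\big|.
\]
Since $F$ is smooth, \eqref{twisted2} allows us to pass the upper limit through the sum over $k$. Then \eqref{twisted1} gives
\[
\limsup_{Q\to\infty}\frac1{Q^2}\sum_{\substack{q\in\cQ\\(q,abN)=1}}|E(q)|\ll_FT^{-1/5}.
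\]
Let $\delta>0$. By \eqref{density}, for large $Q$ the number of $q\in(Q,2Q]$ with $|E(q)|>\delta q$ is
\[
\ll_FQ\big((\log T)^{-1}+\delta^{-1}T^{-1/5}\big).
\]
As $T$ is arbitrary, these $q$ have density zero. Letting $\delta$ tend to $0$ sufficiently slowly proves the theorem. \qed

\subsection{Proof of Corollary \ref{maincor}}
We consider only $q\not\equiv2\bmod4$ with $(q,N)=1$. For such $q$ we have $\phi^*(q)\gg q(\phi(q)/q)^2$. Since $(q/\phi(q))^2$ has bounded mean, $\phi^\flat(q)\ge\delta q$ outside a set of upper density $O(\delta)$.

Apply Lemma \ref{lem:AFE} with $X=1$. Use the large sieve on the range $m\le Q^2$ as a whole, and on dyadic ranges beyond it. This gives
\[
\sum_{\substack{Q<q\le2Q\\(q,N)=1}}\ \sumb_{\chi\bmod q}\big|\Lc\big|^2\ll Q^2\log Q .
\]
The inner sum is therefore at most $q(\log q)^{1+\varepsilon/2}$ for almost all $q$.

Let $\mathcal{X}(q)$ be the set of characters satisfying the condition under consideration. By the Cauchy--Schwarz inequality, it suffices to prove the following. For every $\delta>0$ there is $c>0$ such that
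\begin{equation}\label{enough}
\sum_{\chi\in\mathcal{X}(q)}\big|\Lc\big|\ge c\,\phi^\flat(q)+o(q)
\end{equation}
outside a set of $q$ of upper density at most $\delta$.

\emph{Condition (i).} The functions $1,z,\dots,z^4$ are linearly independent on $I$. Hence there is a smooth function $G$ supported in $I$ with $\widehat G(0)=1$ and $\widehat G(j)=0$ for $-4\le j\le-1$. We apply the proof of Theorem \ref{mainthm} to $\sum_j\widehat G(j)M_j(1;q)$. For almost all $q$ it gives
\[
\sumb_{\chi\bmod q}G(\epsilon_\chi)\Lc=\phi^\flat(q)+o(q),
\]
and \eqref{enough} follows.

\emph{Condition (ii).} Choose $\theta$ and $0<\omega<\frac12$ such that $e^{i\varphi}\in I$ whenever $|\varphi-\theta|\le\omega$. Let $F$ be smooth and not identically zero, with $0\le F\le1$ and support in $\{e^{2i\varphi}:|\varphi-\theta|\le\omega\}$. Then $\widehat F(0)>0$ and $\tRe\big(e^{-2i\theta}\widehat F(-1)\big)\ge0$. Put
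\[
\zeta=\log\frac{B+1}{\widehat F(0)}+i\theta .
\]

We construct a non-negative weight that moves the mean of the first sum in Lemma \ref{lem:AFE} to $e^\zeta$. By parts (a) and (d) of Lemma \ref{lem:RS}, the series $\sum|\lambda(p)|/\sqrt p$ diverges even when restricted to primes with $|\lambda(p)|>p^{-1/4}$, and its terms tend to $0$. For large $p_0$ we can thus find a finite set $\cS$ of such primes $p>p_0$ with $|\lambda(p)|\le\sqrt p$ and
\[
4|\zeta|\le\sigma:=\sum_{p\in\cS}\frac{|\lambda(p)|}{\sqrt p}\le4|\zeta|+1 .
\]
Then $\sum_{p\in\cS}1/p\le\sigma p_0^{-1/4}\le\delta$ if $p_0$ is large enough. We may therefore assume that $q$ has no prime factor in $\cS$. For $p\in\cS$ put
\[
t_p=\frac{|\lambda(p)|}{\sigma\sqrt p},\qquad z_p=\frac{2\sqrt p\,(e^{t_p\zeta}-1)}{\lambda(p)} .
\]
Since $|t_p\zeta|\le|\lambda(p)|/(4\sqrt p)\le\frac14$, we have $|z_p|\le1$. Also $\sum_{p\in\cS}t_p=1$. Consequently
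\[
\mathcal{R}(\chi):=\prod_{p\in\cS}\Big(1+\tRe\big(z_p\overline{\chi}(p)\big)\Big)\ge0,\qquad\prod_{p\in\cS}\Big(1+\frac{z_p\lambda(p)}{2\sqrt p}\Big)=e^\zeta .
\]
By orthogonality, $\sum^\flat_\chi\mathcal{R}(\chi)=\phi^\flat(q)+O_{\cS}(1)$. We expand $\mathcal{R}$ and apply Theorem \ref{mainthm} to each of its finitely many terms. For almost all the $q$ in question, we get
\begin{align*}
\sumb_{\chi\bmod q}F\big(\epsilon(\pi,\chi)\big)\mathcal{R}(\chi)\tRe\Big(e^{-i\theta}\Lc\Big)
&=\phi^\flat(q)\tRe\Big(e^{-i\theta}\big(\widehat F(0)e^\zeta+\widehat F(-1)e^{\bar\zeta}\big)\Big)+o(q)\\
&\ge(B+1)\phi^\flat(q)+o(q).
\end{align*}

If $F(\epsilon(\pi,\chi))\ne0$, then \eqref{FE} shows that $\Lc=\pm\big|\Lc\big|e^{i\varphi}$ with $|\varphi-\theta|\le\omega$. If in addition $\chi\notin\mathcal{X}(q)$, then either the sign is negative or $\big|\Lc\big|\le B$. In both cases $\tRe\big(e^{-i\theta}\Lc\big)\le B$. The characters outside $\mathcal{X}(q)$ therefore contribute at most $B\phi^\flat(q)+O_{\cS,B}(1)$. Since $F\mathcal{R}\le2^{\#\cS}$, we obtain \eqref{enough} with $c=2^{-\#\cS}$. \qed

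\end{document}
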